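\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\bf R}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{I\!I}
\newcommand{\III}{I\!I\!I}
\newcommand{\pg}[1]{\paragraph{#1}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{df}[prop]{Definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\begin{document}

\title{Einstein metrics on the four-ball\\ with a prescribed convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the work of Aleksandrov and Pogorelov, a metric with curvature $K>-1$ on $S^2$ bounds a convex hyperbolic ball. We prove an existence theorem of this kind for Einstein metrics in dimension four. Every metric of positive scalar curvature on $S^3$, and more generally of positive Yamabe type, is induced on the strictly convex boundary of an Einstein metric on the ball, for each sufficiently negative Einstein constant. When the constant is fixed, it is enough that the scalar curvature be non-negative and that a universal local bound on the geometry hold. Neither symmetry nor closeness to a known solution is assumed.

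The main step is an a priori estimate near the boundary. It comes from an analog, in Einstein manifolds, of the horospherical metric of a point of hyperbolic space.

\begin{center}{\bf R\'esum\'e}\end{center}

Nous montrons que toute m\'etrique de type de Yamabe positif sur $S^3$ est induite sur le bord strictement convexe d'une m\'etrique d'Einstein sur la boule de dimension quatre, d\`es que la constante d'Einstein est assez n\'egative. L'estimation principale repose sur un analogue de la m\'etrique horosph\'erique d'un point.
\end{abstract}

\pg{Hyperbolic balls}
A smooth metric with curvature $K>-1$ on $S^2$ is the boundary metric of a convex hyperbolic 3-ball (see \cite{Po}). Schlenker \cite{S02} reads this as a boundary value problem, and compares the induced metric with other boundary data, notably the horospherical metric $I^*=I+2\II+\III$. In dimension 3 the theory now covers other topologies \cite{S06} and convex cores \cite{DS}.

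In higher dimension there are too few hyperbolic metrics to realize arbitrary boundary data. The challenge stated in \cite[sections 6 and 7]{S02} is to obtain existence and uniqueness results for Einstein metrics instead.

\pg{Einstein metrics with a given boundary}
This is the Dirichlet problem for the Einstein equation. It was solved in \cite{S01} near pinched Einstein metrics with convex umbilical boundary. Anderson \cite{An1} showed that the Dirichlet condition is not elliptic, while prescribing the conformal class and the mean curvature is; the local theory of the latter problem is developed in \cite{AH}. Anderson, and Witten \cite{Wi}, also noted that the Dirichlet problem behaves better when the boundary is convex.

The existence results that we know for a prescribed induced metric are perturbative, or assume symmetries. Ours is global.

\begin{main}\label{A}
Let $h$ be a smooth metric on $S^3$ whose conformal class contains a metric of positive scalar curvature. There is $\Lambda_0<0$ such that, for each $\Lambda\le\Lambda_0$, the closed 4-ball carries a smooth metric $g$ with $\ric_g=\Lambda g$, with strictly convex boundary, and which induces $h$ on the boundary.
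\end{main}

\pg{A local condition}
The threshold can be expressed through local quantities only. Call a metric {\bf $\epsilon$-flat} if its injectivity radius is at least $1/\epsilon$, and its curvature tensor and the first ten covariant derivatives of that tensor have norm at most $\epsilon$.

\begin{main}\label{B}
There is a universal $\epsilon>0$ such that every $\epsilon$-flat metric of non-negative scalar curvature on $S^3$ is induced on the strictly convex boundary of a metric $g$ with $\ric_g=-3g$ on the closed 4-ball.
\end{main}

These metrics can have any large diameter and can be far from conformally flat. The corresponding statement is false in dimension 8 (section 6).

\pg{The boundary at infinity}
Much more is known when a conformal class is prescribed at infinity. Graham and Lee \cite{GL} treated classes near the round one. Anderson \cite{An2} gave a degree theory on the 4-ball, with an existence statement for non-negative classes in the component of the round one. The compactness needed for this has since been studied by Chang, Ge and Qing \cite{CGQ,CG}, and recently by Loren \cite{Lo} and by Mazurowski, Wang, Yao and Zhou \cite{MWYZ}, who obtain fillings of positive classes.

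We follow the general scheme of those papers: an estimate near the boundary, exclusion of interior bubbles, and a count modulo 2. We use none of their theorems. At finite distance the second fundamental form is an unknown, which is not determined locally, and the main task is to control it.

\pg{The horospherical metric of a point}
In the duality of \cite{S02}, a point of hyperbolic space corresponds to a hypersurface in the space of horospheres, on which the induced metric is round. Now let $p$ be a point deep inside an Einstein manifold with boundary metric $h$, and let $r$ be the distance from $p$. The metric $4e^{-2r}h$ on the boundary plays the same role. Up to error terms, its scalar curvature and its volume are at most those of the unit sphere, and the Sobolev inequality then forces it to be almost round. At infinity, this comparison is due to Dutta and Javaheri \cite{DJ} and to Li, Qing and Shi \cite{LQS}; it is also the basis of the Liouville theorem of \cite{CG}.

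At finite distance the errors involve the second fundamental form. We show that the Gauss equation makes them quartic in $dr$. On a 3-dimensional boundary, this is small enough to characterize horoballs (theorem \ref{horoball}), and the a priori estimate follows.

\pg{What remains open}
We obtain existence only. We do not reach all metrics of positive scalar curvature with a fixed Einstein constant, nor the Ricci-flat case.

\section{The Dirichlet problem}

From now on, Einstein manifolds are connected, have dimension 4, and satisfy $\ric_g=-3g$. We write $M$ for the boundary, $h$ for its metric, $S$ for the scalar curvature of $h$, and $\nu$ for the exterior normal. The Weingarten operator is $B=\nabla\nu$, with trace $H$ and trace-free part $B^\circ$. The Gauss equation reads
\begin{equation}\label{gauss}
S+6=H^2-|B|^2=\tfrac23H^2-|B^\circ|^2 .
\end{equation}
A {\bf filling} of a metric $h$ on $S^3$ is a smooth Einstein metric on the closed 4-ball $X$ which induces $h$. Two fillings are equivalent if they differ by a diffeomorphism fixing $M$ pointwise.

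\pg{An elliptic formulation}
Let $g_0$ be a filling with strictly convex boundary. For $g$ near $g_0$ and $h$ near $g_0|_M$, let $V^c=g^{ab}(\Gamma^c_{ab}(g)-\Gamma^c_{ab}(g_0))$ be the DeTurck vector field, and define $w$ by $e^{2w}=\frac13\tr_h(g|_M)$. Consider the system
\begin{equation}\label{bvp}
\begin{gathered}
\ric_g+3g-\tfrac12{\cal L}_Vg=0\quad\mbox{in }X,\\
V=0,\qquad g|_M=e^{2w}h,\qquad H^2-|B|^2-6=e^{-2w}(S_h-w)\quad\mbox{on }M.
\end{gathered}
\end{equation}
The second boundary condition consists of five equations, since it only says that the trace-free part of $g|_M$ vanishes.

\begin{lemma}\label{elliptic}
The solutions of (\ref{bvp}) which are $C^3$-close to $g_0$ are exactly the nearby fillings of $h$ with $V=0$. The system is elliptic, of index $0$.
\end{lemma}

\begin{proof}
A filling with $V=0$ is a solution by (\ref{gauss}). Conversely, for a solution, the Bianchi identity gives $\Delta V+\ric_g(V)=0$. Since $\ric_g<0$ and $V|_M=0$, we get $V=0$, so $g$ is Einstein. The scalar curvature of $e^{2w}h$ is $e^{-2w}(S_h-4\Delta w-2|dw|^2)$. Hence (\ref{gauss}) and the last condition give $4\Delta w+2|dw|^2=w$, and $w=0$ by the maximum principle.

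The principal part of the interior equation is the Laplacian. To check the complementing condition, take $k=\kappa\,e^{i\xi\cdot y-t}$ on the flat half-space $t\ge0$, with $|\xi|=1$ and with the index $0$ for $t$. The second boundary condition gives $\kappa_{ij}=c\,\delta_{ij}$. The first is $\dv\,k=\frac12d\,\tr\,k$. Its tangential part gives $\kappa_{0j}=-\frac i2(\kappa_{00}+c)\xi_j$, and its normal part then gives $c=0$. The variation of $B$ is therefore a non-zero multiple of $\kappa_{00}\,\xi\otimes\xi$, and the last condition becomes
$$\kappa_{00}\,\langle(H\Id-B)\xi,\xi\rangle=0 .$$
As $H\Id-B$ is positive definite, $\kappa=0$.

The problem stays elliptic when this tensor is deformed linearly to $\Id$. At the end of the deformation the principal part is that of the problem with prescribed conformal class and mean curvature, which has index $0$ \cite[section 3]{An1}.
\end{proof}

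\pg{Local structure}
A filling $g$ is {\bf non-degenerate} if every infinitesimal Einstein deformation which vanishes on $TM$ has the form ${\cal L}_Zg$ with $Z|_M=0$. Let $(h_\tau)$ be a path of metrics, polynomial in $\tau$. We give the $C^\infty$ quotient topology to the set of pairs $(\tau,[g])$, where $g$ is a filling of $h_\tau$ with strictly convex boundary.

\begin{lemma}\label{local}
This space is Hausdorff. Near $(\tau_0,[g_0])$ it is homeomorphic, preserving $\tau$, to the zero set of a real analytic germ $f(\tau,v)$ from $\R\times\R^d$ to $\R^d$. The non-degenerate fillings are the zeros where $\det\partial_vf\ne0$.
\end{lemma}

\begin{proof}
Isometries which fix $M$ pointwise, between two convergent sequences of metrics, subconverge to an isometry between the limits. This gives the first assertion. Since the only isometry of $g_0$ fixing $M$ is the identity, it also shows that an equivalence between two metrics close to $g_0$ is close to the identity.

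The operator $\Delta-3$ on vector fields is invertible under the Dirichlet condition. So for $g$ close to $g_0$ there is a unique harmonic diffeomorphism $\phi:(X,g)\to(X,g_0)$ near the identity and fixing $M$. Harmonicity means that $V(\phi_*g)=0$. Thus each nearby class contains exactly one nearby solution of (\ref{bvp}).

The system is analytic in $(\tau,g)\in\R\times C^{6,\alpha}$, and its solutions are smooth by elliptic regularity \cite{ADN}. The Lyapunov--Schmidt reduction gives $f$.

Linearizing the first part of the proof of lemma \ref{elliptic}, the kernel at a solution $g$ consists of the infinitesimal Einstein deformations which vanish on $TM$ and satisfy $V'(k)=0$. The operator $Z\mapsto V'({\cal L}_Zg)$ is close to $\Delta-3$, so it is invertible under the Dirichlet condition. Hence the kernel is trivial exactly when $g$ is non-degenerate.
\end{proof}

\pg{Collars}
Let $X$ be any complete Einstein manifold with boundary, and put $E(t,z)=\exp_z(-t\nu)$. We compare $E^*g$ with
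$$g_h=dt^2+e^{-2t}h ,$$
which is the metric of a horoball when $h$ is Euclidean. Norms are taken with respect to $g_h$.

\begin{df}
$X$ has a {\bf collar of depth $T$} if $E$ embeds $[0,T]\times M$ and $\|E^*g-g_h\|_{C^3}\le\eta$ there.
\end{df}

The constant $\eta>0$ is fixed once and for all, so small that the Weingarten operators $B_t$ of the level sets of $t$ satisfy $\frac12\le B_t\le2$. In particular $M$ is strictly convex. So minimizing segments are geodesics, and the Laplacian and Bishop--Gromov comparisons hold in $X$. The {\bf depth} of a point is its distance to $M$; in the collar it equals $t$.

\begin{lemma}\label{reg}
If $h$ is $1$-flat and $X$ has a collar of depth $T$, then $E^*g$ is bounded in $C^5$ on $[0,T-1]\times M$ by a constant depending only on $T$. If $h$ ranges over a compact set of smooth metrics, it is bounded there in every $C^k$.
\end{lemma}

\begin{proof}
Near a point of $M$, extend harmonic coordinates of $h$ to harmonic functions of $g$, and add a harmonic function vanishing on $M$. On a half-ball of definite size this gives coordinates in which $g$ is bounded in $C^{2,\alpha}$.

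In these coordinates $g$ solves the Einstein equation in harmonic form. Its boundary conditions include $g^{ab}\Gamma_{ab}^c=0$, the vanishing of the trace-free part of $g|_M$ with respect to $h$, and $H^2-|B|^2=S+6$. This problem has the same principal part as (\ref{bvp}), and is uniformly elliptic since $\frac12\le B\le2$. The regularity theory for non-linear elliptic boundary problems \cite{ADN} bounds $g$ in $C^8$, and in every $C^k$ in the second case.

Away from $M$ we use interior harmonic coordinates. Passing to the coordinates given by $E$ costs two derivatives.
\end{proof}

\pg{A splitting lemma}
We will use twice the following standard argument.

\begin{lemma}\label{split}
Let $g=dt^2+h_t$ be an Einstein metric on $[0,T)\times M$, with $M$ connected, $H>0$ and $S\ge0$ at $t=0$. Let $\beta$ be a Lipschitz function with $\Delta\beta\le3$ weakly. If $\beta+t\ge0$, with equality at an interior point, then $h$ is flat and $g=g_h$.
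\end{lemma}

\begin{proof}
By (\ref{gauss}), $H\ge3$. The Riccati equation $\partial_tH_t=|B_t|^2-3\ge H_t^2/3-3$ gives $H_t\ge3$, that is, $\Delta t\le-3$. So $\beta+t$ is superharmonic, and vanishes identically. Then $H_t=3$ and $|B_t|^2=3$, so $B_t=\Id$ and $g=g_h$. This metric is Einstein only if $h$ is Ricci-flat, hence flat.
\end{proof}

\section{The horospherical metric of a point}

In this section $T_0$ is a large universal constant and $\delta=4e^{-T_0}$. The letters $c,C$ denote positive constants which do not depend on $T_0$. We set $\omega=2\pi^2$, the volume of $S^3$.

Let $X$ be a complete Einstein manifold with $1$-flat boundary and a collar of depth $T_0$. Let $p$ be a point of depth at least $T_0$, and let $r$ be the restriction of $d(p,\cdot)$ to $M$. Where $r$ is differentiable, put
$$q=|\nabla r|^2,\qquad \gamma=(1-q)^{-1/2}.$$
Thus $1/\gamma$ is the cosine of the angle between $\nu$ and the segment coming from $p$.

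\pg{Volume}

\begin{lemma}\label{vol}
We have $q\le\delta$, and
\begin{equation}\label{mass}
\int_M\frac{dv_h}{\gamma\sinh^3r}\ \le\ \omega\,\frac{\mathrm{Vol}\,B(p,1)}{\mathrm{Vol}\,B_{H^4}(1)}\ \le\ \omega .
\end{equation}
\end{lemma}

\begin{proof}
Follow a segment from $p$ to $M$ after the last time it has depth $T_0$. The speed $a=-t'$ starts non-negative, and $a'\ge(1-a^2)/2$ because $B_t\ge\frac12$. The remaining length is at least $T_0$, so $a\ge\tanh(T_0/2)$ on arrival. This gives $q\le\delta$.

Let $J(v,\rho)$ be the volume density in polar coordinates at $p$. The directions $v$ whose geodesic minimizes up to $M$ are mapped onto $M$ by taking the end point, with Jacobian $\gamma J(v,r)$. For those directions $J(v,\rho)/\sinh^3\rho$ is non-increasing on $(0,r]$. The area formula gives (\ref{mass}).
\end{proof}

\pg{Curvature}
The next inequality says that $4e^{-2r}h$ has scalar curvature at most $6$, up to terms of higher order. No term of the form $|B^\circ|\,q$ remains in it.

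\begin{lemma}\label{curv}
The function $r$ is semi-concave, with a uniform constant. Both in the sense of upper barriers and in the sense of distributions,
\begin{equation}\label{ineq}
\dv(\gamma\nabla r)+\frac S4\ \le\ \frac q2+6e^{-2r}+C\,(q^2+S^2+e^{-4r}) .
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in M$, and move $p$ by a distance $\theta>0$ along a segment to $z$. This gives the usual smooth upper barrier $f$ for $d(p,\cdot)$ at $z$, with gradient of norm $1$ and with $\Delta_Xf\le3\coth(r-\theta)$ at $z$. The choice $\theta=r(z)-1$ gives a uniform bound on the Hessian, hence the semi-concavity.

On $TM$ we have $\mathrm{Hess}_Xf=\mathrm{Hess}_Mf+B/\gamma$, with $\gamma$ now computed from $f$. The orthogonal projection of $TM$ to the level set of $f$ induces the metric $h-df^2$, whose inverse is $h^{-1}+\gamma^2\nabla f\otimes\nabla f$. Taking the trace,
$$\gamma\,\Delta_Xf=\dv(\gamma\nabla f)+H+\gamma^2\langle B\nabla f,\nabla f\rangle .$$
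By (\ref{gauss}), $H^2=9+\frac32(S+|B^\circ|^2)$. Since $\frac32\le H\le6$, this gives $H\ge3+\frac S4-CS^2+c|B^\circ|^2$. As $B>0$ and $\gamma\ge1$,
\begin{align*}
H+\gamma^2\langle B\nabla f,\nabla f\rangle&\ge H+\tfrac H3q-|B^\circ|q\\
&\ge3+\tfrac S4+q-C(q^2+S^2).
\end{align*}
On the other hand,
$$3\gamma\coth r\le3+\tfrac32q+6e^{-2r}+C(q^2+e^{-4r}).$$
Letting $\theta\to0$ gives (\ref{ineq}) in the barrier sense.

By ellipticity it then holds wherever $r$ is twice differentiable, which is almost everywhere. The mollifications of $r$ have Hessians which are bounded from above and converge almost everywhere, so Fatou's lemma gives the distributional statement.
\end{proof}

\pg{Flat boundaries}
The round metrics conformal to $\R^3$ are the metrics $U_{\sigma,y}^4|dz|^2$, with
$$U_{\sigma,y}(z)=\Big(\frac{2\sigma}{\sigma^2+|z-y|^2}\Big)^{1/2}.$$
We use the theorem of Bianchi and Egnell \cite{BE}: if $u\in L^6(\R^3)$ and $\nabla u\in L^2$, then
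\begin{equation}\label{be}
\|\nabla u\|_2^2-\tfrac34\,\omega^{2/3}\|u\|_6^2\ \ge\ c\inf_{a,\sigma,y}\|\nabla(u-aU_{\sigma,y})\|_2^2 .
\end{equation}

\begin{prop}\label{bubble}
Let $r:\R^3\to[T_0,\infty)$ be Lipschitz, with $q\le\delta$. Assume that (\ref{ineq}) holds weakly with $S=0$, and that $\int(\gamma\sinh^3r)^{-1}\le\omega$. Put $u=\sqrt2\,e^{-r/2}$ and $s=e^{\inf r}$. If $T_0$ is large enough, then:
\begin{enumerate}
\item $\int(\gamma\sinh^3r)^{-1}\ge(1-C\delta)\,\omega$;
\item there is $U=aU_{\sigma,y}$, with $\frac12\le a\le2$ and $cs\le\sigma\le Cs$, such that $\|u-U\|_6\le C/s$.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $u^4\le4s^{-2}\le\delta$, that $qu^2=4|\nabla u|^2$, and that $u^6\le\sinh^{-3}r$. In particular $u\in L^6$. Set
$$N=\int u^6,\qquad D=\int|\nabla u|^2,\qquad Q=\int q|\nabla u|^2\le\delta D .$$
Testing (\ref{ineq}) against $\chi^2u^2$ gives
$$\int\chi^2u^2\gamma q\le2\int\chi u^2\gamma|\nabla r||\nabla\chi|+\int\chi^2u^2\Big(\frac q2+\frac32u^4+Cq^2+Cu^8\Big).$$
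Take standard cut-off functions of larger and larger balls. Then $\int u^2|\nabla\chi|^2\to0$ by H\"older's inequality. It follows first that $D$ is finite, and then that
\begin{equation}\label{DN}
D\le\tfrac34N+C(Q+s^{-2}N).
\end{equation}
Since $1/\gamma\ge1-q$, the volume bound gives
\begin{equation}\label{ND}
N\le\omega+16s^{-2}D .
\end{equation}
So $D$ and $N$ are bounded. The Sobolev inequality $D\ge\frac34\omega^{2/3}N^{1/3}$ and (\ref{DN}) give $N\ge(1-C\delta)\omega$, which proves the first point.

By (\ref{DN}) and (\ref{ND}), the left-hand side of (\ref{be}) is at most $C(Q+s^{-2})$. So there is $U=aU_{\sigma,y}$ with
\begin{equation}\label{close}
\|\nabla(u-U)\|_2^2\le C(Q+s^{-2})\le C\delta .
\end{equation}
In particular $\|u-U\|_6$ is small, and $a$ is close to $1$.

We now compare $\sigma$ with $s$. The ball $B(y,\sigma)$ carries a definite part of $\int u^6$, while $u^6\le8s^{-3}$. Hence $\sigma\ge cs$. In the other direction, (\ref{ineq}) gives
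$$-\dv(\gamma\nabla u^2)=u^2\big(\dv(\gamma\nabla r)-\gamma q\big)\le Cs^{-2}u^2 .$$
Choose $z$ with $u(z)^2\ge1/s$. The De Giorgi--Moser estimate for subsolutions gives $\int_{B(z,s)}u^6\ge c$. So $\int_{B(z,s)}U^6\ge c$, which forces $\sigma\le Cs$.

It remains to bound $Q$. We split $\R^3$ into three sets.
\begin{itemize}
\item Where $|\nabla u|\ge2|\nabla U|$, we have $q|\nabla u|^2\le4\delta|\nabla(u-U)|^2$.
\item Where $|\nabla u|<2|\nabla U|$ and $u\ge U/2$, we have $q|\nabla u|^2\le C|\nabla U|^4/U^2$. The integral of this function over $\R^3$ is at most $C\sigma^{-2}$.
\item Where $|\nabla u|<2|\nabla U|$ and $u<U/2$, we use $|\nabla U|\le U/|z-y|$ and get $q|\nabla u|^2\le16\,\delta\,(u-U)^2/|z-y|^2$.
\end{itemize}
With Hardy's inequality, $Q\le C\delta\|\nabla(u-U)\|_2^2+Cs^{-2}$. For small $\delta$, (\ref{close}) then gives $\|\nabla(u-U)\|_2\le C/s$, and the second point follows.
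\end{proof}

We now fix $T_0$ so that the proposition holds and $C\delta<\frac12$. We also require $2C\delta$ to be smaller than the constant in Anderson's regularity theorem \cite[Theorem 3.2]{An0}. That theorem bounds the harmonic radius from below, for bounded Ricci curvature, in a region where all small balls have almost Euclidean volume.

\section{Estimates near the boundary}

\pg{A characterization of horoballs}

\begin{thm}\label{horoball}
There is a universal $T_1>T_0$ with the following property. Let $X$ be a complete Einstein manifold with non-empty boundary, each component of which is isometric to $\R^3$. If $X$ has a collar of depth $T_1+1$, then it is a horoball of $H^4$.
\end{thm}

\begin{proof}
Let $p$ have depth at least $T_0$. By proposition \ref{bubble}, each component of $M$ contributes more than $\omega/2$ to the integral in (\ref{mass}). So $M$ is connected. We write $u,U,s,y$ for the data attached to $p$ by the proposition; thus $\log s$ is the depth of $p$.

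{\it Going deeper.} We claim that, for suitable constants $K$ and $T_1$, each point $p$ of depth at least $T_1$ has a companion $p'$ whose data satisfy
\begin{equation}\label{step}
s'\ge2s,\qquad |y'-y|\le Ks .
\end{equation}
Let $L\ge1$ be a constant to be chosen, and take $T_1\ge T_0+L$ large in terms of $L$. If $d(p,p')\le L$, the proposition applies to $p'$. Moreover $e^{-L}s\le s'\le e^Ls$ and $u'\ge e^{-L/2}u$, so that
$$\int_{B(y,s)}U'^6\ge ce^{-3L}.$$
Since $U'(z)\le C\sqrt{s'}/|z-y'|$, it follows that $|y'-y|\le Ks/2$ for some $K=K(L)\ge1$.

Let $A$ be the annulus $Ks\le|z-y|\le2Ks$, on which $U\ge c/(K\sqrt s)$. Join $p$ to each point of $A$ by a segment, and mark on it the point at distance $L$ from $p$. By the Bishop--Gromov inequality, the closed ball of radius $L$ about $p$ is covered by $n(L)$ unit balls centered in it. Hence there are $p'$ with $d(p,p')\le L$, and $A'\subset A$ of measure at least $|A|/n(L)$, such that $r'\le r-L+1$ on $A'$.

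Both $\|u-U\|_6$ and $\|u'-U'\|_6$ are at most $Ce^L/s$. For $T_1$ large, Chebyshev's inequality therefore gives a point $z\in A'$ where $u\ge U/2$ and $U'\ge u'/2$. At this point
$$\frac{c\,e^{L/2}}{K\sqrt s}\le U'(z)\le\frac{C\sqrt{s'}}{Ks}.$$
So $s'\ge c\,e^Ls$, with $c$ independent of $L$. We choose $L$ with $ce^L\ge2$, and (\ref{step}) follows.

{\it A Busemann function.} Start from a point of depth $T_1$ and iterate. We get points $p_k$ with $s_k\to\infty$ and $|y_k|\le C's_k$. Along a subsequence, $\sqrt{s_k}\,U_k$ converges locally uniformly to a positive constant. Moreover
$$\|\sqrt{s_k}\,(u_k-U_k)\|_6\le Cs_k^{-1/2}\to0 .$$
The functions $r_k$ are $1$-Lipschitz, so $r_k-r_k(0)\to0$ locally uniformly on $M$.

Let $\beta$ be a limit of $d(p_k,\cdot)-r_k(0)$. It is $1$-Lipschitz, vanishes on $M$, and satisfies $\Delta\beta\le3$. So $\beta+t\ge0$ in the collar. Consider the point at distance $1$ from $0$ on a segment towards $p_k$. At a limit of these points $\beta=-1$ and $t\le1$, so $\beta+t=0$ and $t=1$. By lemma \ref{split}, the collar is that of a horoball.

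Einstein metrics are analytic \cite{DK}, so $X$ is hyperbolic. Its universal cover is a convex subset of $H^4$ whose boundary contains a whole horosphere, hence a horoball. The covering is trivial because $M$ is simply connected.
\end{proof}

\pg{The a priori estimate}
Put $T=T_1+2$.

\begin{df}
A compact Einstein manifold with boundary is {\bf tame} if it has a collar of depth $T$, with $\|E^*g-g_h\|_{C^3}<\eta$.
\end{df}

This is an open condition. It turns out to improve itself, whatever the topology.

\begin{thm}\label{apriori}
There is $\epsilon_0\in(0,1)$ such that, if $X$ is tame and its boundary is $\epsilon_0$-flat, then $E$ embeds $[0,T+1]\times M$ and $\|E^*g-g_h\|_{C^3}\le\eta/2$ there.
\end{thm}

\begin{proof}
Otherwise there are tame manifolds $X_i$ with $\epsilon_i$-flat boundaries, $\epsilon_i\to0$, and points $z_i\in\partial X_i$ such that the conclusion fails on the normal segment from $z_i$. The pointed boundaries converge to $\R^3$.

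Let $p_i$ be points of depth at least $T_0$, at bounded distance from $z_i$. Along a subsequence, their functions $r_i$ converge locally uniformly to a function $r$ on $\R^3$. By the uniform semi-concavity, the gradients converge almost everywhere. Lemmas \ref{vol} and \ref{curv} and Fatou's lemma show that $r$ satisfies the hypotheses of proposition \ref{bubble}. The first point of that proposition and (\ref{mass}) give
$$\liminf\frac{\mathrm{Vol}\,B(p_i,1)}{\mathrm{Vol}\,B_{H^4}(1)}\ge1-C\delta .$$
The same bound then holds for smaller radii.

By the choice of $T_0$, the harmonic radius is bounded from below at depth at least $T_0+1$, on bounded neighborhoods of $z_i$. At depth at most $T-1$ we have lemma \ref{reg}. So a subsequence of $(X_i,z_i)$ converges to a complete Einstein manifold with boundary, smoothly in the interior and in $C^4$ in the collar coordinates.

The limit has a collar of depth $T-1$, and its boundary components are isometric to $\R^3$. By theorem \ref{horoball} it is a horoball. In a horoball $E$ is a diffeomorphism and $E^*g=g_h$. This contradicts the choice of $z_i$ for large $i$.
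\end{proof}

\section{Compactness}

We return to fillings of $S^3$. A set of $\epsilon_0$-flat metrics has {\bf bounded depth} if there is a common bound on the depth of all points in all their tame fillings.

\pg{Bounding the depth}

\begin{lemma}\label{depth}
Let $\cal H$ be a compact set of smooth metrics on $S^3$.
\begin{enumerate}
\item If they are $\epsilon_0$-flat with $S\ge0$, then $\cal H$ has bounded depth.
\item If they have positive Yamabe type, then for each large enough $\lambda$ the set $\lambda^2\cal H$ consists of $\epsilon_0$-flat metrics and has bounded depth.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that points $p_i$ have depths $\rho_i\to\infty$. By lemma \ref{reg} we may assume that the collars converge. A limit $\beta$ of $d(p_i,\cdot)-\rho_i$ satisfies $\Delta\beta\le3$ and $\beta+t\ge0$. Equality holds along the limit of the shortest segments from $p_i$ to $M$. Lemma \ref{split} then gives a flat metric on $S^3$, which is impossible.

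(2) The first assertion is clear. In the rest of the proof the constants depend on $\cal H$. For each $h\in\cal H$ choose $\phi$ such that $e^{-2\phi}h$ has positive scalar curvature. By compactness, we can arrange that $\phi$ is uniformly bounded in $C^2$ and that, for the metric $\lambda^2h$,
$$\Delta\phi-\tfrac12|\nabla\phi|^2+\tfrac S4\ge c\lambda^{-2}.$$
Let $p$ have depth at least $T_0$ in a tame filling of $\lambda^2h$, and let $z$ be a minimum point of $r-\phi$. An upper barrier for $r$ at $z$ has the same gradient as $\phi$, and its Hessian is at least that of $\phi$. So (\ref{ineq}) gives
$$c\lambda^{-2}\le C\lambda^{-4}+Ce^{-2r(z)}.$$
For $\lambda$ large, $r(z)\le\log(C\lambda)$, and this bounds the depth of $p$.
\end{proof}

\pg{No bubbles in the ball}
The topological argument below is the one used at infinity in \cite{CGQ}.

\begin{prop}\label{compact}
Let $\cal H$ be a compact set of $\epsilon_0$-flat metrics on $S^3$, of bounded depth. The set of equivalence classes of tame fillings of its elements is compact.
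\end{prop}

\begin{proof}
Take a sequence of such fillings. By lemma \ref{reg} their collars are bounded in every $C^k$. Their diameters are bounded from above and their volumes from below. By the Bishop--Gromov inequality they are uniformly non-collapsed.

Suppose that the curvature is unbounded, and rescale at its maximum points. The limit $Z$ is complete, Ricci-flat, not flat, and has Euclidean volume growth. Its curvature is in $L^2$ by \cite[Theorem 1.13]{CN}. By \cite{BKN} it is asymptotically locally Euclidean, with a single end modelled on $\R^4/G$. The group $G$ is non-trivial, by Bishop's inequality.

A large compact piece $Z_0$ of $Z$, with boundary $S^3/G$, embeds in the ball and so in $S^4$. The Mayer--Vietoris sequence shows that $Z_0$ is a rational homology ball. Thus $Z$ has Euler characteristic $\chi=1$ and signature $\mathrm{sign}=0$. By \cite{CH}, a non-trivial spherical space form in $S^4$ has for its group either the quaternion group of order 8 or the binary icosahedral group of order 120.

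The Gauss--Bonnet and signature formulas give (see \cite{Na})
$$2\big(\chi-1/|G|\big)\ge3\,|\mathrm{sign}-\eta_G| ,$$
where $\eta_G$ is the eta invariant of $S^3/G$. For $Z$ this implies $3|\eta_G|<2$.

The same inequality applies to Kronheimer's spaces \cite{Kr} for the two groups above. They have $(\chi,|\mathrm{sign}|)=(5,4)$ and $(9,8)$. This gives $3|\eta_G|\ge9/4$ and $3|\eta_G|\ge361/60$ respectively, a contradiction.

So the curvature is bounded, and a subsequence converges smoothly modulo diffeomorphisms. These can be taken to respect the collar coordinates near $M$, hence to fix $M$. The limit is tame by theorem \ref{apriori}.
\end{proof}

\section{Existence}

\pg{Round boundaries}
The geodesic ball of radius $R$ in $H^4$ is tame when $R$ is large. Its boundary is round, with mean curvature $H_0=3\coth R$.

\begin{lemma}\label{round}
Up to equivalence, this ball is the only filling of its boundary metric with $H>0$. It is non-degenerate.
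\end{lemma}

\begin{proof}
By (\ref{gauss}), any such filling has $H\ge H_0$, with equality exactly at the umbilical points. We use the hyperbolic Shi--Tam inequality, in the form proved by Kwong \cite{Kw}: if a compact spin 4-manifold has scalar curvature at least $-12$, and its boundary has $H>0$ and is isometric to this geodesic sphere, then $\int H\le\int H_0$. Hence $B=\coth R\,\Id$.

Glue to the filling the exterior of the ball in $H^4$. The resulting metric is $C^{1,1}$ and Einstein, so it is analytic in harmonic coordinates, and therefore hyperbolic. It is complete and simply connected, so it is $H^4$. This proves uniqueness.

Non-degeneracy is known from \cite{S01}; here is a short proof. Let $k$ be an infinitesimal Einstein deformation which vanishes on $TM$. The linearized Gauss and Codazzi equations show that the variation $\dot B$ is trace-free and divergence-free.

Let $\psi$ be a trace-free, divergence-free tensor on the unit sphere, with $\nabla^*\nabla\psi=\mu\psi$. Let $a(\rho)$ be the component along $\psi$ of $\sinh^{-2}\!\rho\;k$ on the sphere of radius $\rho$. This component decouples from the others, and satisfies
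$$a''+3\coth\rho\;a'=\frac{\mu+2}{\sinh^2\rho}\,a .$$
It is bounded near $0$, hence tends to $0$ there, and $a(R)=0$. By the maximum principle $a=0$. The component of $\dot B$ along $\psi$ is $a'(R)/2$, so $\dot B=0$.

By the Gauss and Codazzi equations, the linearized Weyl tensor $\dot W$ now vanishes on $M$. It is divergence-free, and this equation is conformally covariant. So in the Poincar\'e model a positive multiple of $\dot W$ has harmonic Euclidean components, and $\dot W=0$.

Thus $k$ preserves constant curvature to first order, and $k={\cal L}_Zg$ because the ball is simply connected. The field $Z$ preserves both fundamental forms of $M$ to first order, so it agrees on $M$ with a Killing field, which we subtract.
\end{proof}

\pg{Counting modulo 2}
We use analyticity in place of transversality, as in Dancer's global bifurcation theory \cite{Da}.

\begin{prop}\label{path}
Let $(h_\tau)_{0\le\tau\le1}$ be a polynomial path of $\epsilon_0$-flat metrics on $S^3$, of bounded depth. If $h_0$ is a round metric of large radius, then each $h_\tau$ has a tame filling.
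\end{prop}

\begin{proof}
Let $\cal M$ be the space of pairs $(\tau,[g])$, with $g$ a tame filling of $h_\tau$. It is compact by proposition \ref{compact}. Since tameness is open, lemma \ref{local} describes it locally. Let $n(\tau)$ be the number of non-degenerate elements over $\tau$.

Consider a chart $f(\tau,v)=0$ centered over $\tau_0$, and complexify $f$. Let $\Sigma$ be the union of the irreducible components of the germ $\{f=0\}$ on which $\det\partial_vf$ does not vanish identically. It contains all the non-degenerate zeros. Each of these components is a curve on which $\tau$ is not constant.

After shrinking the chart, the determinant vanishes on $\Sigma$ at most at the center, and $\tau$ is a finite covering of $\Sigma$ minus the center onto a punctured disc. Let $m$ be its degree, with $m=0$ if $\Sigma$ is empty. Complex conjugation preserves the fibers over real points. So for real $\tau\neq\tau_0$ close to $\tau_0$, the number of non-degenerate real zeros is congruent to $m$ modulo 2, on both sides of $\tau_0$.

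It follows by compactness that only finitely many points over $\tau_0$ are limits of non-degenerate elements. Take disjoint charts about them. For $\tau$ near $\tau_0$ these charts contain all the non-degenerate elements over $\tau$. Hence $n(\tau)$ is finite, with constant parity, on a punctured neighborhood of $\tau_0$. The parity of $n$ is therefore constant outside a finite subset of $[0,1]$.

By lemma \ref{round} and compactness, $n(\tau)=1$ for small $\tau$. So all but finitely many fibers of $\cal M$ are non-empty. By compactness, all of them are.
\end{proof}

\pg{Proofs of the main results}
We use the theorem of Marques \cite{Ma} that the space of metrics of positive scalar curvature on $S^3$ is path-connected. A continuous path of metrics is approximated by its Bernstein polynomials, in each $C^k$ norm and with the same end points.

\begin{proof}[Proof of theorem \ref{A}]
Join $h$ within its conformal class to a metric of positive scalar curvature, and then to the unit round metric. Positivity of the Yamabe constant is an open condition, so we obtain a polynomial path $(h_\tau)$ of metrics of positive Yamabe type from the round metric to $h$.

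By lemma \ref{depth}, proposition \ref{path} applies to $(\lambda^2h_\tau)$ for every large enough $\lambda$. Let $g$ be a tame filling of $\lambda^2h$. Then $\lambda^{-2}g$ induces $h$, has strictly convex boundary, and has Einstein constant $-3\lambda^2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
First let $h$ have $S>0$ and be $\epsilon'$-flat for some $\epsilon'<\epsilon_0$. Join the round metric to $h$ through metrics with $S>0$. Multiply this path by a large constant $\lambda^2$, and then rescale $\lambda^2h$ down to $h$. All the metrics on the resulting path are $\epsilon'$-flat with $S>0$.

The injectivity radius depends continuously on the metric in the $C^2$ topology \cite{Eh}. So a close polynomial approximation of the path consists of $\epsilon_0$-flat metrics with $S>0$. It has bounded depth by lemma \ref{depth}, and $h$ has a tame filling by proposition \ref{path}.

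Now put $\epsilon=\epsilon_0/2$, and let $h$ be $\epsilon$-flat with $S\ge0$. Since $h$ is not Ricci-flat, the Ricci flow approximates it smoothly by metrics with $S>0$. For small times these have tame fillings, by the first case. By lemma \ref{depth} and proposition \ref{compact}, a subsequence of the fillings converges to a tame filling of $h$.
\end{proof}

\section{Furthermore}

\pg{Higher dimensions}
The obstruction found at infinity by Gursky and Han \cite{GH} also applies at finite distance. Suppose that $\ric_g=-7g$ on the 8-ball, and that the boundary is convex with $S>0$. The Gauss equation gives $H>7$.

Solve $\Delta f=8f$ with $f=1$ on the boundary. By Bochner's formula, $\varphi=f^2-|df|^2$ is superharmonic. On the boundary, with $b=\partial_\nu f>0$, we have $\varphi=1-b^2$ and $\partial_\nu\varphi=2b(Hb-7)$. At a minimum point of $\varphi$ this gives $b\le7/H<1$. So $\varphi>0$ and $b<1$ everywhere.

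The metric $f^{-2}g$ has the same boundary metric as $g$. Its scalar curvature is $56\varphi>0$, and its mean curvature is $H-7b>0$. For the Gromov--Lawson metrics on $S^7$ used in \cite{GH}, the index theorem excludes such a metric on the ball. So theorem \ref{A} fails on $S^7$, for every negative Einstein constant.

\pg{Other boundary metrics}
By (\ref{gauss}), a strictly convex filling can only exist if $S>-6$; this is the counterpart of the condition $K>-1$. Lemma \ref{elliptic} uses only that $H\Id-B$ is positive definite, which follows from $S>-6$ and $H>0$.

To extend theorem \ref{B} to all metrics with $S>0$, one would need an upper bound on $H$ when the boundary is not close to a horosphere. This would be an analog of Weyl's estimate for convex surfaces, and we do not have one. It is also natural to ask whether theorem \ref{A} holds with the induced metric replaced by $I+2\II+\III$.

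\end{document}
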